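\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\gH}{\mathfrak H}
\newcommand{\h}{\mathsf h}
\newcommand{\vs}{\varsigma}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
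\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Reflectionless Matrix Potentials]{Reflectionless Matrix-Valued Schr\"odinger Operators with Arbitrarily Many Spectral Gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the reflectionless $m\times m$ Schr\"odinger operators with a given semibounded spectrum whose complement is a regular Widom domain with the Direct Cauchy Theorem. Each such operator is determined by one unitary matrix per gap. All families of unitary matrices occur if and only if the gap lengths satisfy a square summability condition. The cases of no gap and one gap are the matrix theorems of Borg and Hochstadt type; with two or more gaps there are irreducible potentials. We also classify the periodic, locally square integrable potentials whose spectrum has uniform maximal multiplicity.

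Under a further summability condition, valid for homogeneous spectra, translation is a linear flow and all potentials are almost periodic. For $m\ge2$ and rationally independent frequencies this condition is necessary. In particular, the scalar almost periodicity theorem fails for $2\times2$ potentials, even when the total gap length is finite.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Belokolos, Gesztesy, Makarov, and Sakhnovich \cite{BGMS03} determined all reflectionless self-adjoint operators $H=-d^2/dx^2+Q$ in $L^2(\R)^m$ whose spectrum is a half-line with at most one gap. We consider the same problem for
\[
\Sigma=[0,\infty)\setminus\bigcup_{j\in J}(a_j,b_j),\qquad \Omega=\C\setminus\Sigma,
\]
where $J$ is finite or countable and the gaps are disjoint bounded subintervals of $(0,\infty)$.

We write $I$ for the identity matrix, $U(m)$ for the unitary group, and $|\cdot|$ for Lebesgue measure. Further, $k=z^{1/2}$ with $\Im k\ge0$, and $Q_x=Q(\cdot+x)$. The space $U(m)^J$ carries the product topology. By $\cR_m(\Sigma)$ we denote the set of all $Q=Q^*\in L^1_{\rm loc}(\R)^{m\times m}$, in the limit point case at $\pm\infty$, such that $\spec(H)=\Sigma$ and the diagonal Green's matrix $g(z,x)$ satisfies, for every $x$,
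\begin{equation}\label{refl}
\Re g(\lambda+i0,x)=0\quad\text{for a.e. }\lambda\in\Sigma .
\end{equation}
This is the reflectionless property of \cite[Definition 2.7]{BGMS03}.

We recall two earlier results. The first extends theorems of Borg \cite{Bo46} and Hochstadt \cite{Ho65}; its gapless case goes back to \cite{CGHL00}.

\begin{theorem}[\cite{BGMS03}]\label{old}
If $J=\emptyset$, then $\cR_m(\Sigma)=\{0\}$. If there is one gap, then each $Q\in\cR_m(\Sigma)$ is diagonalized by a constant unitary matrix, and the diagonal entries are translates of the one-gap Lam\'e potential.
\end{theorem}

The second concerns scalar potentials. The set $\Sigma$ is \emph{homogeneous} if for some $c>0$ one has $|\Sigma\cap(\lambda-\delta,\lambda+\delta)|\ge c\delta$ for all $\lambda\in\Sigma$ and $\delta>0$.

\begin{theorem}[\cite{SY95}]\label{SY}
If $\Sigma$ is homogeneous and $\sum_j(b_j-a_j)<\infty$, then $\cR_1(\Sigma)$ is homeomorphic to $U(1)^J$ and consists of Bohr almost periodic functions.
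\end{theorem}

The scalar theory is now known to rest on the following weaker assumption (see \cite{SY97}, \cite{VY14}, \cite{DY16}, \cite{BLY24}). A function on $\Omega$ is of Smirnov class if its lift to the unit disk is.

\begin{hypothesis}\label{hyp}
$\Omega$ is Dirichlet regular, and its Green's function $G$ satisfies the Widom condition $\sum_j\max_{[a_j,b_j]}G(\cdot,-1)<\infty$. Moreover, the Direct Cauchy Theorem $($DCT$)$ holds:
\[
f(z)=\frac1{2\pi i}\int_\Sigma\frac{f(\lambda+i0)-f(\lambda-i0)}{\lambda-z}\,d\lambda,\qquad z\in\Omega,
\]
for all $f$ of Smirnov class with $\int_\Sigma|f(\lambda\pm i0)|(1+\lambda)^{-1}d\lambda<\infty$.
\end{hypothesis}

Homogeneous sets, and in particular finite-gap sets, satisfy Hypothesis \ref{hyp} \cite{SY97}.

If $\cR_m(\Sigma)\ne\emptyset$, then $\Im k$ has a least harmonic majorant $\h$ in $\Omega$ (Lemma \ref{flow}), the Martin function at infinity. Write $\h=\Im\Theta$ on $\C\setminus[0,\infty)$, with $\Theta$ holomorphic and $\Re\Theta(-1)=0$, and put
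\[
h_j=\max_{[a_j,b_j]}\h,\qquad \eta_j=\pm\Re\Theta(\lambda\pm i0),\quad\lambda\in(a_j,b_j).
\]
Our first main result is the classification.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp} and let $m\ge1$. There is a map $\cA\colon\cR_m(\Sigma)\to U(m)^J$ with the following properties.

$(i)$ $\cA$ is injective, and $\cA(VQV^*)=V\cA(Q)V^*$ for $V\in U(m)$. If $\cA(Q)=(U_j)$, then $\cA(\ol Q)=(U_j^t)$, and $\cA(Q_x)$ is simultaneously unitarily equivalent to $(e^{2i\eta_jx}U_j)$. The spectrum of $H$ is purely absolutely continuous, of uniform multiplicity $2m$.

$(ii)$ $\cA$ is surjective if and only if
\begin{equation}\label{G}
\sum_{n=0}^\infty\big|[n^2,(n+1)^2]\setminus\Sigma\big|^2<\infty .
\end{equation}
In this case $\cR_m(\Sigma)\subset L^2_{\rm loc}$, and $\cA$ is a homeomorphism for the topology of $L^2_{\rm loc}$.
\end{theorem}

We call $Q$ \emph{Stepanov almost periodic} if $x\mapsto Q_x|_{[0,1]}\in L^2$ is almost periodic. For matrix potentials this property depends on a second condition,
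\begin{equation}\label{F}
\sum_{j\in J}h_j(1+a_j)^{-1/2}<\infty .
\end{equation}

\begin{theorem}\label{dyn}
Assume Hypothesis \ref{hyp} and \eqref{G}.

$(i)$ Suppose that $m=1$ or that \eqref{F} holds; the latter is true if $\Sigma$ is homogeneous. Then there is a homeomorphism $\cA_\infty\colon\cR_m(\Sigma)\to U(m)^J$ which turns translation by $x$ into $(U_j)\mapsto(e^{2i\eta_jx}U_j)$. Every $Q\in\cR_m(\Sigma)$ is Stepanov almost periodic. It is Bohr almost periodic if $\sum_j(b_j-a_j)<\infty$.

$(ii)$ Suppose that $m\ge2$, that \eqref{F} fails, and that the $\eta_j$ are rationally independent. Then $\cR_m(\Sigma)$ contains a real symmetric potential which is not Stepanov almost periodic.

$(iii)$ There are sets $\Sigma$ as in $(ii)$ with $\sum_j(b_j-a_j)<\infty$.
\end{theorem}

Thus for a spectrum with $n$ gaps, $\cR_m(\Sigma)$ is homeomorphic to $U(m)^n$, with a linear translation flow. The next statement shows why Theorem \ref{old} stops at $n=1$.

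\begin{corollary}\label{alg}
Assume Hypothesis \ref{hyp} and let $\cA(Q)=(U_j)$. A unitary matrix commutes with $Q$ a.e.\ if and only if it commutes with all $U_j$. Hence $Q$ is diagonalized by a constant unitary matrix if and only if the $U_j$ commute. If \eqref{G} holds and there are at least two gaps, then $\cR_m(\Sigma)$ contains irreducible potentials for every $m$.
\end{corollary}

For periodic potentials no assumption on the spectrum as a set is needed.

\begin{corollary}\label{per}
Let $Q=Q^*\in L^2_{\rm loc}(\R)^{m\times m}$ be $p$-periodic, and suppose that $H$ has uniform multiplicity $2m$ and $\min\spec(H)=0$. Then $\Sigma=\spec(H)$ is the spectrum of a scalar $p$-periodic potential in $L^2_{\rm loc}$. The $p$-periodic $m\times m$ potentials with spectrum $\Sigma$ of uniform multiplicity $2m$ are exactly the elements of $\cR_m(\Sigma)\cong U(m)^J$.
\end{corollary}

\begin{remark}
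$(i)$ Already for $m=1$, the Widom condition is what makes the Abel map well defined, and DCT is equivalent to its injectivity on divisors (see \cite{SY97}, \cite{Yu11}). For the scalar situation without DCT see \cite{VY14}, \cite{DY16}, \cite{DLS26}.

$(ii)$ Condition \eqref{G} covers both finite total gap length and the square summable gaps of Marchenko and Ostrovskii \cite{MO75}. We know of no earlier version of Theorem \ref{main}\,$(ii)$, even for $m=1$.

$(iii)$ We have not been able to remove the independence assumption from Theorem \ref{dyn}\,$(ii)$. The same assumption appears in \cite{VY14}, where the loss of almost periodicity has a different cause, the failure of DCT.
\end{remark}

A family of finite-gap matrix potentials was constructed from matrix pencils by Gesztesy and Sakhnovich \cite{GS03}; its completeness for at most one gap is shown in \cite{BGMS03}. We follow instead the reproducing kernel method of Sodin and Yuditskii \cite{SY97}, in the form given to it in \cite{VY14} and \cite{DY16}. Characters are replaced by unitary representations, whose Hardy spaces were studied by Widom \cite{Wi71}. For scalar Dirac potentials, Zhang \cite{Zh26} recently used a condition of the type \eqref{F} as a sufficient condition for almost periodicity, and verified it for homogeneous sets. The Green integrals in Lemma \ref{pot} also occur in that work.

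Section \ref{s2} collects the tools. Section \ref{s3} constructs Weyl--Titchmarsh matrices from unitary representations. Section \ref{s4} proves the classification and its consequences, and Section \ref{s5} proves Theorem \ref{dyn}\,$(ii)$, $(iii)$.

\section{Preliminaries on Weyl--Titchmarsh Matrices and Widom Domains}\label{s2}

Let $Q=Q^*\in L^1_{\rm loc}$ be in the limit point case, with $\spec(H)=\Sigma$. Let $\psi_\pm(z,x)$ be the Weyl solutions with $\psi_\pm(z,0)=I$, and let $M_\pm(z)=\psi_\pm'(z,0)$. These two matrices determine $Q$ \cite{GS00a}. Put
\begin{equation}\label{M}
g=(M_--M_+)^{-1},\qquad \cM=\begin{pmatrix}I\\M_+\end{pmatrix}g\,(I,\ M_-),\qquad \cJ=\begin{pmatrix}0&I\\-I&0\end{pmatrix}.
\end{equation}
Then $g=g(\cdot,0)$, and $g>0$ on $(-\infty,0)$. Since $\pm M_\pm$ are Herglotz matrices, so are $g$ and $\cM-\cJ/2$. The latter is the $2m\times2m$ Weyl--Titchmarsh matrix of $H$.

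Let $T=T(z,x)$ be the transfer matrix from $0$ to $x$, and write $f^\sharp(z)=f(\bar z)^*$. The matrix $\cM$ of $Q_x$ is $\cM_x=T\cM T^\sharp$, and
\begin{equation}\label{T}
\|T(z,x)^{\pm1}\|\le C_x(1+|z|)e^{|x|\Im k}.
\end{equation}
For $x\ge0$ the blocks of $T\cM$ are the Green's matrix at $(x,0)$ and its derivatives. Let $E_xu$ consist of the value and the derivative of $(H+1)^{-1}u$ at $x$. The resolvent identity gives
\begin{equation}\label{res}
(T\cM)(z)=(T\cM)(-1)+(z+1)E_xE_0^*+(z+1)^2E_x(H-z)^{-1}E_0^* .
\end{equation}
As $k\to\infty$ nontangentially in $\C_+$, and locally uniformly in $x$,
\begin{equation}\label{as}
M_\pm=\pm ikI+o(1),\qquad \psi_+(z,x)=e^{ikx}(I+o(1)).
\end{equation}
For nonreal rays in the $z$-plane this follows from \cite{CG01}. The Phragm\'en--Lindel\"of principle extends it across the negative axis.

\begin{lemma}\label{strong}
Condition \eqref{refl} holds for all $x$ if and only if
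\begin{equation}\label{refl2}
M_-(\lambda+i0)=M_+(\lambda+i0)^*\quad\text{for a.e. }\lambda\in\Sigma.
\end{equation}
\end{lemma}

\begin{proof}
If \eqref{refl2} holds, then $\Re\cM=0$ on $\Sigma$, hence $\Re\cM_x=0$ there.

For the converse we split $Q$ into irreducible blocks and so assume it irreducible. Fix $\lambda$ at which $M_\pm$ and $g$ have finite boundary values and \eqref{refl} holds for all rational $x$. By continuity,
\[
Z(x)=2T(\lambda,x)\Re\cM(\lambda+i0)T(\lambda,x)^*=\begin{pmatrix}0&N(x)\\N(x)^*&N_2(x)\end{pmatrix}
\]
for all $x$. Moreover $Z'=\mathcal BZ+Z\mathcal B^*$ with $\mathcal B=\big(\begin{smallmatrix}0&I\\Q-\lambda&0\end{smallmatrix}\big)$. The upper blocks give $N^*=-N$ and $N'=N_2$. Since $N_2$ is self-adjoint, $N_2=0$ and $N$ is constant. The lower right block gives $[Q,N]=0$, so $N$ is an imaginary scalar. But $N=gM_-+(M_+g)^*$ has the real trace $m+2\Re\tr(gM_+)$. Hence $0=N=g(M_--M_+^*)$.
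\end{proof}

Let $\gH$ be the matrix Hardy space $H^2$ of the half-plane $\Im k>1$. We use the matrix Gelfand--Levitan method \cite{Ro60} in the following form.

\begin{lemma}\label{GL}
Let $M$ be an $m\times m$ Herglotz matrix whose measure $\mu$ is supported in $[0,\infty)$ and has a positive definite density on a set of positive measure. If $f(k)=M(k^2)-ikI$ belongs to $\gH$, then $M=M_+$ for a self-adjoint $Q\in L^2_{\rm loc}([0,\infty))$ in the limit point case. The map $f\mapsto Q$ is continuous from $\gH$ to $L^2_{\rm loc}$.
\end{lemma}

\begin{proof}
The function $\phi(s)=\frac1{2\pi i}\int_{\Im k=2}\cos(ks)f(k)k^{-1}dk$ is even and self-adjoint. By Plancherel's theorem it lies in $H^1_{\rm loc}(\R)$ and depends continuously on $f$. Let $\Pi$ be the integral operator with kernel $\Pi(x,y)=\phi(x-y)-\phi(x+y)$.

For $u\in C_0^\infty((0,\infty))^m$ put $\hat u(k^2)=\int k^{-1}\sin(kx)u(x)\,dx$. Integration of $\hat u^\sharp f\hat u\,dz$ over the parabola $\Im k=2$ gives
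\[
\int\hat u^*\,d\mu\,\hat u=(u,(I+\Pi)u).
\]
Let $\Pi_x$ be the compression of $\Pi$ to $L^2(0,x)^m$. By Fatou's lemma and the assumption on the density, $I+\Pi_x$ is positive definite, hence invertible. So the Gelfand--Levitan equation
\[
K(x,y)+\Pi(x,y)+\int_0^xK(x,s)\Pi(s,y)\,ds=0,\qquad 0\le y\le x,
\]
has a unique solution, and $\mu$ is a Dirichlet spectral measure for $Q=2\frac d{dx}K(x,x)$. Here
\[
K(x,x)=\phi(2x)-\phi(0)+\Pi(x,\cdot)(I+\Pi_x)^{-1}\Pi(\cdot,x).
\]
The map $x\mapsto\Pi(x,\cdot)$ is $C^1$ with values in $L^2_{\rm loc}$. Thus the last term is $C^1$, and it depends continuously in $C^1_{\rm loc}$ on $\phi\in H^1_{\rm loc}$. This gives $Q\in L^2_{\rm loc}$ and the continuity.

The minimal operator is nonnegative, hence in the limit point case \cite{CG03}. Therefore $M$ and $M_+$ have the same measure, and their asymptotics show that $M=M_+$.
\end{proof}

We turn to function theory on a regular Widom domain $\Omega$. Let $z\colon\D\to\Omega$ be a universal covering with $z(0)=-1$ and $z(\bar\zeta)=\ol{z(\zeta)}$. Its group $\Gamma$ is free, with one generator $\gamma_j$ for each gap. Functions on $\Omega$ are identified with their lifts. Conversely, a function on $\D$ is regarded as a function of $z\notin[0,\infty)$, or of $k\in\C_+$, by taking the branch through $\zeta=0$. For functions on $\D$ we put $f^\sharp(\zeta)=f(\bar\zeta)^*$, and $f(0)$ means the value at $\zeta=0$.

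Let $\rho\colon\Gamma\to U(m)$ be a representation. A function $f$ with $m$ columns has \emph{monodromy} $\rho$ if $f\circ\gamma=f\rho(\gamma)^{-1}$ for $\gamma\in\Gamma$. We orient the generators so that this means
\[
f(\lambda-i0)=f(\lambda+i0)U_j\quad\text{on }(a_j,b_j),\qquad U_j=\rho(\gamma_j),
\]
and we identify $\rho$ with $(U_j)\in U(m)^J$. Let $\cN$ denote the Smirnov class in $\D$, entrywise for matrices. The following facts are known (see \cite{SY97}, \cite{VY14}).

\smallskip
(W1) \cite[Theorem D]{SY97} A nonzero Herglotz function which is meromorphic in $\Omega$, and whose poles satisfy the Blaschke condition in $\D$, is an outer function times a quotient of Blaschke products. In particular, Herglotz functions holomorphic in $\Omega$ lie in $\cN$, and $z$ is outer. By \eqref{res} and polarization, $T\cM\in\cN$ for $x\ge0$.

(W2) Harmonic measure $\omega_z$ is equivalent to Lebesgue measure on $\Sigma$. Almost every $\zeta\in\T$ corresponds to a boundary point $\lambda+i\vs0$, where $\vs=\vs(\zeta)=\pm1$. The Herglotz function $\Lambda(z)=\int(1+t)(t-z)^{-1}d\omega_{-1}(t)$ equals $1$ at $z=-1$, and $\Lambda=i\vs|\Lambda|$ on $\T$. For $\Gamma$-invariant $u\ge0$,
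\[
\frac1{2\pi}\int_{\partial\Omega}u\,\frac{|d\lambda|}{1+\lambda}=\int_\T\frac u{|\Lambda|}.
\]
Here $\partial\Omega$ consists of both sides of $\Sigma$, and $\int_\T$ is the normalized integral.

(W3) \cite{Po76} Let $b$ be the Blaschke product with zeros $\Gamma(0)$, and $\Delta$ the Blaschke product with the zeros of $b'$, which are those of $\Lambda$. Then $b'/\Delta$ is outer and $|b'|=\sum_\gamma|\gamma'|$ a.e.\ on $\T$. Consequently the functions $\pi_\gamma=b\gamma'/(b'\gamma)$ satisfy $\Delta\pi_\gamma\in H^\infty$, $\pi_\gamma(0)=\delta_{\gamma,\rm id}$, and $\pi_\gamma\circ\beta=\pi_{\gamma\beta}$ for $\beta\in\Gamma$. On $\T$ they are nonnegative with sum $1$, and $\sum_\gamma\int_\T\pi_\gamma\,(u\circ\gamma)=\int_\T u$ for $u\in L^1(\T)$.
\smallskip

We also use the double cover $\wt\Omega=\{k\in\C:k^2\in\Omega\}$, with boundary $\wt\Sigma$, gap set $\cO=\R\setminus\wt\Sigma$, and Green's function $\wt G$. Since $G(k^2,k_0^2)=\wt G(k,k_0)+\wt G(k,-k_0)$, it is a regular Widom domain whenever $\Omega$ is. On $\wt\Omega$ we regard $\h$ as a function of $k$. Note that \eqref{G} implies $|\cO|<\infty$.

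\begin{lemma}\label{pot}
Suppose that $\Omega$ is regular and $|\cO|<\infty$. Then $\h$ exists, and uniformly for $\mu\in\cO$ and $\kappa\ge1$,
\begin{gather}
\frac1\pi\int_\cO\wt G(\mu,s)\,ds=\h(\mu),\qquad \int_\cO\wt G(\mu,s)(s-\mu)^2ds\le C\h(\mu),\label{mom}\\
G(\mu^2,-\kappa^2)\asymp\frac{\kappa\,\h(\mu)}{\kappa^2+\mu^2}.\label{Gh}
\end{gather}
If $\Sigma$ is homogeneous, then $\sum_jh_j<\infty$.
\end{lemma}

\begin{proof}
Let $R\ge\max(1+|\cO|,|\Im k_0|)$. The set $\{t\in\wt\Sigma:R\le|t-\Re k_0|\le2R\}$ has measure at least $R$. Its image under $R/(k-k_0)$ lies in the closed unit disk and has capacity bounded below. Hence
\begin{equation}\label{cap}
\wt G(k,k_0)\le C+\log^+(R/|k-k_0|).
\end{equation}
So $\int_\cO\wt G(\cdot,s)\,ds$ is bounded on $\cO$. The Riesz decomposition of $|\Im k|$ now gives $\h=|\Im k|+\frac1\pi\int_\cO\wt G(\cdot,s)\,ds$, and $\h$ is bounded on $\cO$.

We use a barrier in the spirit of \cite{Be80}. The function $2\h(k)/R+\Re\big((k-\mu)^2\big)/R^2$ is harmonic in $\wt\Omega$, nonnegative on $\R$, and at least $1$ on the circle $|k-\mu|=R$. Hence a harmonic function which vanishes on $\wt\Sigma$ and is at most $1$ in this disk is at most $2\h(\mu)/R$ at $\mu$. Let $s\in\cO$ with $|s-\mu|=4R\ge4(1+|\cO|)$. Starting from \eqref{cap} and applying this in each variable, we get $\wt G(\mu,s)\le C\h(s)\h(\mu)/R^2$. This proves \eqref{mom}.

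By Poisson's formula,
\begin{equation}\label{Po}
\wt G(k,\mu)=\frac1\pi\int_\cO\wt G(\mu,s)\Im\frac1{s-k}\,ds,\qquad k\in\C_+ .
\end{equation}
The ratio $(\kappa^2+\mu^2)/(\kappa^2+s^2)$ and its inverse are at most $2+2(s-\mu)^2$. Thus \eqref{mom} and Jensen's inequality give \eqref{Gh}.

Finally, the Poisson integral of $\chi_\cO$, taken in both half-planes, is superharmonic in $\wt\Omega$ and lies between $0$ and $1$. Its Riesz decomposition gives $\frac1\pi\int_\cO\wt G(\mu,s)r(s)\,ds\le1$, where $r(s)=\frac1\pi\int_{\wt\Sigma}(t-s)^{-2}dt$. Integration in $\mu$ yields $\int_\cO\h r\le|\cO|$. On $O=(a_j^{1/2},b_j^{1/2})$, homogeneity at $b_j$ with $\delta=b_j-a_j$ gives $r\ge c/|O|$. Also $\h$ is concave on $O$, being a regularized logarithmic potential of a measure on $\wt\Sigma$. Hence $\int_O\h r\ge ch_j/2$.
\end{proof}

\section{Reflectionless Pairs with Prescribed Monodromy}\label{s3}

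In this section and the next we assume Hypothesis \ref{hyp}.

\begin{definition}
A \emph{pair} consists of $m\times m$ matrix functions $M_\pm$ such that $\pm M_\pm$ are Herglotz, $M_--M_+$ is invertible, the matrix $\cM$ in \eqref{M} is holomorphic in $\Omega$, $g>0$ on $(-\infty,0)$, and \eqref{refl2} holds.

A \emph{frame} of the pair consists of $Y=\binom AB$ and $X=(D,\ C)$ in $\cN$, with $m\times m$ blocks, such that
\[
\cM=YX\ \text{ in }\D,\qquad X=i\vs Y^*\ \text{ a.e.\ on }\T .
\]
\end{definition}

Each $Q\in\cR_m(\Sigma)$ gives a pair, by Lemma \ref{strong}. Every frame satisfies
\begin{equation}\label{wr}
g=AD,\quad B=M_+A,\quad C=DM_-,\quad X\cJ^{-1}Y=CA-DB=I,
\end{equation}
so we may specify a frame by its block $A$.

\begin{lemma}\label{frame}
Every pair has a frame. It is unique up to $(Y,X)\mapsto(YV,V^{-1}X)$ with constant $V\in U(m)$. In particular, $Y$ has a monodromy $\rho\in U(m)^J$.
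\end{lemma}

\begin{proof}
By (W1), $\cM\in\cN$, and $\cM$ has rank $m$. The Beurling--Lax theorem gives $\cM=Y_0X_0$, with $Y_0$ a $2m\times m$ inner function and $X_0\in\cN$. Let $A_0,D_0$ be their first blocks. By \eqref{refl2} we have $-i\vs g>0$ on $\T$, so
\[
W=-i\vs D_0(A_0^*)^{-1}=A_0^{-1}(-i\vs g)(A_0^*)^{-1}>0 .
\]
Since $A_0^{\pm1}$ and $D_0^{\pm1}$ are of bounded type, $\log\|W^{\pm1}\|$ is integrable. By the Wiener--Masani theorem \cite{WM57}, $W=OO^*$ with $O^{\pm1}\in\cN$. For $Y=Y_0O$ and $X=O^{-1}X_0$ we get $D=i\vs A^*$. Then $C=DM_-=i\vs B^*$ by \eqref{refl2}.

If $(\wt Y,\wt X)$ is another frame, then $V=A^{-1}\wt A=X\cJ^{-1}\wt Y$ lies in $\cN$ and is unitary on $\T$. The same holds for $V^{-1}$. So $V$ is a unitary constant. The last claim follows by applying this to $(Y\circ\gamma,X\circ\gamma)$.
\end{proof}

For $s=0,1$ put
\[
\langle f_1,f_2\rangle_s=\frac1{2\pi}\int_{\partial\Omega}f_1f_2^*\,\frac{|d\lambda|}{(1+\lambda)^s}.
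\]
Let $\cH_s(\rho)$ be the space of rows $f\in\cN$ with monodromy $\rho$ and $\langle f,f\rangle_s<\infty$. A matrix is said to belong to $\cH_s(\rho)$ if its rows do.

\begin{lemma}\label{ker}
$(i)$ There is an $m\times m$ matrix $K_s\in\cH_s(\rho)$ with $\langle f,K_s\rangle_s=f(0)$ for all $f\in\cH_s(\rho)$, and $K_s(0)>0$. Moreover, $i\vs(1+\lambda)^{1-s}K_s^*$ is the boundary function of some $D_s\in\cN$ with $D_s(0)=I$.

$(ii)$ If $K\in\cH_s(\rho)$ and $i\vs(1+\lambda)^{1-s}K^*$ is the boundary function of some $D\in\cN$, then $K=D(0)^*K_s$.

$(iii)$ $K_s$ and $D_s$ depend continuously on $\rho$, locally uniformly in $\D$.
\end{lemma}

\begin{proof}
$(i)$ Let $o$ be outer with $|o|^2=|\Lambda|(1+\lambda)^{s-1}$ on $\T$. By (W2), $f\mapsto f/o$ maps $\cH_s(\rho)$ isometrically onto a closed subspace of the row-valued $H^2$. So $K_s$ exists. For scalar $u\in H^\infty$ put
\[
f_u=\sum_{\gamma\in\Gamma}\pi_\gamma\cdot\big((o\Delta u)\circ\gamma\big)\,\rho(\gamma).
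\]
Since $|o\Delta|$ is $\Gamma$-invariant, (W3) shows that $f_u\in oH^\infty$, that $f_u$ has monodromy $\rho$, and that $f_u(0)=(o\Delta u)(0)I$. Thus evaluation at $0$ is onto, and $K_s(0)>0$. By the last formula in (W3),
\[
(o\Delta u)(0)I=\langle f_u,K_s\rangle_s=\int_\T u\,\Delta K_s^*/\bar o .
\]
Hence $\Delta K_s^*/\bar o\in H^2$, with value $(o\Delta)(0)I$ at $0$. Multiplication by $\Lambda/(o\Delta)\in\cN$ gives $D_s$.

$(ii)$ For $f\in\cH_s(\rho)$ the product $fD$ is single-valued, and DCT gives $\langle f,K\rangle_s=f(0)D(0)$.

$(iii)$ Let $\rho_n\to\rho$. The corresponding functions $K_s/o$ and $\Delta K_s^*/\bar o$ are bounded in $H^2$. Any weak limit point gives $K$ and $D$ as in $(ii)$, with $D(0)=I$. So it is the kernel for $\rho$.
\end{proof}

\begin{theorem}\label{pairs}
For each $\rho\in U(m)^J$ the functions
\[
A^\rho=K_1(0)^{-1}K_1,\quad B^\rho=(z+1)K_0,\quad D^\rho=D_1K_1(0)^{-1},\quad C^\rho=D_0
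\]
form a frame of a pair $M^\rho_\pm$. The measure of its matrix $\cM-\cJ/2$ is absolutely continuous, with density of rank $2m$ a.e.\ on $\Sigma$.

Conversely, if a pair has a frame with monodromy $\rho$, then with $S=A(0)$ and $P=M_+(-1)$,
\begin{equation}\label{aff}
A=SA^\rho,\qquad g=Sg^\rho S^*,\qquad M_\pm=(S^*)^{-1}M_\pm^\rho S^{-1}+P .
\end{equation}
\end{theorem}

\begin{proof}
Drop the superscripts and define $\cM=YX$. It is single-valued, $X=i\vs Y^*$ on $\T$, and $\cM(-1)=\big(\begin{smallmatrix}K_1(0)^{-1}&I\\0&0\end{smallmatrix}\big)$. DCT, applied to $(\cM-\cM(-1))/(z+1)$, gives
\begin{equation}\label{rep}
\cM(z)=\cM(-1)+\frac1{2\pi}\int_{\partial\Omega}YY^*\Big(\frac1{\lambda-z}-\frac1{\lambda+1}\Big)|d\lambda| .
\end{equation}
Thus $\cM-\cJ/2$ is Herglotz. In particular $YX-X^\sharp Y^\sharp=\cJ$, that is, $(Y,\ X^\sharp)\binom X{-Y^\sharp}=\cJ$. Both factors are square, so $\binom X{-Y^\sharp}\cJ^{-1}(Y,\ X^\sharp)$ is the identity. This means
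\[
X\cJ^{-1}Y=I,\qquad Y^\sharp\cJ Y=0,\qquad X\cJ X^\sharp=0 .
\]

Put $M_+=BA^{-1}$ and $M_-=D^{-1}C$. These functions are meromorphic in $\Omega$. The last display shows that $M_\pm^\sharp=M_\pm$ and $AD=(M_--M_+)^{-1}$, so that \eqref{M} holds. The boundary relation gives \eqref{refl2}. For $\Im z>0$ the matrix $N=-i(YX-X^*Y^*-\cJ)$ is nonnegative, and
\begin{align*}
v^*Nv&=-iY^*\cJ Y=2A^*(\Im M_+)A&&\text{for }v=\cJ^{-1}Y,\\
v^*Nv&=-i(X^\sharp)^*\cJ X^\sharp=-2(D^\sharp)^*(\Im M_-)D^\sharp&&\text{for }v=\cJ^{-1}X^\sharp .
\end{align*}
So $\pm M_\pm$ are Herglotz. By DCT, $g(z)=\frac1{2\pi}\int_{\partial\Omega}AA^*(\lambda-z)^{-1}|d\lambda|$, which is positive definite for $z<0$. Thus $M_\pm$ is a pair. The ranges of $Y$ on the two sides of $\Sigma$ are the graphs of $M_\pm(\lambda+i0)$. They are transversal, so the density in \eqref{rep} has rank $2m$.

Now take any frame with monodromy $\rho$. Since $g$ is Herglotz and positive on $(-\infty,0)$, its measure integrates $(1+\lambda)^{-1}$. The measure of $\cM-\cJ/2$ integrates $(1+\lambda)^{-2}$. Hence
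\[
S^{-1}A\in\cH_1(\rho),\qquad S^*(B-PA)/(z+1)\in\cH_0(\rho).
\]
Lemma \ref{ker}\,$(ii)$ applies to both, with the functions $D(S^*)^{-1}$ and $(C-DP)S$. The latter equals $I$ at $0$ by \eqref{wr}. So $S^{-1}A=A^\rho$ and $S^*(B-PA)=B^\rho$. These identities determine $X$ as well, and \eqref{aff} follows.
\end{proof}

It remains to control the pairs at high energies.

\begin{lemma}\label{high}
Assume \eqref{G}. There are $S>0$ and $P=P^*$, continuous in $\rho$, such that $f_\pm(k)=M_\pm(k^2)\mp ikI$ belongs to $\gH$ for the pair \eqref{aff}. The maps $\rho\mapsto f_\pm\in\gH$ are continuous.
\end{lemma}

\begin{proof}
Put $\ell_n=|\cO\cap[n,n+1]|$ for $n\in\mathbb Z$. By \eqref{G}, $(n\ell_n)\in\ell^2$. Call a family of matrix measures \emph{dominated} if their variations on $[n,n+1)$ are bounded by one sequence in $\ell^2$. Compare $\int(t-k)^{-1}d\nu(t)$ with $\sum_n\nu([n,n+1))(n-k)^{-1}$. This shows that the Cauchy transforms of a dominated family are bounded in the Banach algebra $\gH\cap H^\infty$, with uniformly small contributions from large $|n|$. Hence they form a precompact set there. All bounds below are uniform in $\rho$.

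For any pair put $F(k)=-2ik\,g(k^2)$ and $L=\log F$. The exponential Herglotz representation of $g$ \cite{GT00} has density $0$ on $(-\infty,0)$ and $I/2$ on $\Sigma$. Therefore
\begin{equation}\label{L}
L(k)=L_\infty+\int_\cO\frac{\xi(t)}{t-k}\,dt,\qquad \xi(t)=\xi(t)^*=-\xi(-t),\quad\|\xi\|\le\tfrac12,
\end{equation}
with $L_\infty$ self-adjoint. For $M^\rho_\pm$, the matrix $L_\infty$ is the uniform limit of $L(i\kappa)$, so it is continuous in $\rho$. Choose $S=e^{-L_\infty/2}$ and pass to the pair \eqref{aff}. Its own representation \eqref{L} has $L_\infty=0$.

Now $kL(k)=\int t\xi(t)(t-k)^{-1}dt$ comes from a dominated family. Hence
\[
M_+-M_--2ikI=2ik(e^{-L}-I)
\]
ranges over a precompact subset of $\gH$.

The function $iF^{-1}$ is Herglotz in $k$, with no linear term. Let $\nu$ be its measure and $\nu_s$ the singular part. The density of $\nu$ is $e^{-L}/\pi$ on $\wt\Sigma$, where $L=L^*$, and zero on $\cO$. Let $k=n+i$ and $p(t)=\pi^{-1}|t-k|^{-2}$. Since $e^{-L}\ge I-L$ on $\wt\Sigma$ and $L$ is a Poisson integral,
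\begin{align*}
\int\frac{d\nu_s(t)}{|t-k|^2}&=\Re e^{-L(k)}-\int_{\wt\Sigma}e^{-L}p\,dt\\
&\le\Re\big(e^{-L(k)}-I+L(k)\big)+\int_\cO(I-\Re L)p\,dt .
\end{align*}
The first term is $O((1+n^2)^{-1})$, because $kL$ is bounded. Next,
\[
\int_{\cO\cap[l,l+1]}\|L\|\,dt\le C(\ell_{l-1}+\ell_l+\ell_{l+1}).
\]
Indeed, the part of $\xi$ in $[l-1,l+2]$ is handled by the $L^2$ bound for the Hilbert transform, and the rest contributes at most $|\cO|/2$ to $\|L\|$. Thus
\[
\tr\nu_s([n,n+1))\le\frac C{1+n^2}+C\sum_l\frac{\ell_l}{1+(n-l)^2}.
\]
After multiplication by $|n|\le|l|+|n-l|$ the right side is in $\ell^2$, by Young's inequality. So the measures $|t|\,d\nu_s(t)$ are dominated.

The measures of $M_+$ and $-M_-$ add up to that of $-g^{-1}=2ikF^{-1}$. In the variable $t=\lambda^{1/2}>0$ this is $4t^2d\nu(t)$. There is no linear term, and no atom at $0$ since $-g^{-1}<0$ on $(-\infty,0)$. By \eqref{refl2} the two absolutely continuous parts agree. Hence the measure of $M_++M_-$ lies between $\pm4t^2d\nu_s$. As $4t^2/(t^2-k^2)=2t/(t-k)+2t/(t+k)$, the sum $M_++M_-$ is a self-adjoint constant plus the Cauchy transform of a dominated measure. Choose $P$ so that the constant vanishes.

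Then $f_\pm$ lie in a fixed compact subset of $\gH$. In particular $f_\pm(i\kappa)\to0$ uniformly, so $P$ is continuous in $\rho$. Pointwise continuity and compactness give continuity in $\gH$.
\end{proof}

\section{Extensions of the Theorems of Borg, Hochstadt, and Sodin--Yuditskii}\label{s4}

For $Q\in\cR_m(\Sigma)$, exactly one frame has $A(0)>0$. We call it \emph{normalized} and define $\cA(Q)$ to be its monodromy. We first determine how frames move under translation, then prove Theorem \ref{main}, and then shift the normalization to infinity.

\begin{lemma}\label{flow}
Let $Q\in\cR_m(\Sigma)$ have a frame $A$ with monodromy $(U_j)$. Then $\h$ exists, and
\[
A_x=e^{-ix\Theta}\psi_+(\cdot,x)A
\]
is a frame of $Q_x$, with monodromy $(e^{2i\eta_jx}U_j)$.
\end{lemma}

\begin{proof}
It suffices to treat $x>0$. Let $(\wt Y,\wt X)$ be a frame of $Q_x$ and put $V=\wt A^{-1}\psi_+A$, so that $TY=\wt YV$. By \eqref{wr},
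\[
V=\wt X\cJ^{-1}(T\cM)\cJ^{-1}Y,\qquad V^{-1}=X\cJ^{-1}T^{-1}\wt Y .
\]
So $V\in\cN$, and $V$ is invertible throughout $\D$. The identity $\cM_x=T\cM T^\sharp$ shows that $V$ is unitary on $\T$. Thus $V$ is inner, and $u=-\log|\det V|$ is a nonnegative harmonic function on $\Omega$.

Every $f\in\cN$ satisfies $\log^+|f(\zeta)|=o(1/(1-|\zeta|))$. At $k=i\kappa$, $\kappa\ge1$, the Schwarz--Pick lemma gives $1/(1-|\zeta|)\le\kappa$. Since $\det A\det D=\det g\sim(2\kappa)^{-m}$, we get $\log|\det A|=o(\kappa)$, and likewise for $\wt A$. By \eqref{as}, $u=mx\kappa+o(\kappa)$ at $k=i\kappa$. The Herglotz representation of $u$ in the half-plane $\Im k>0$ now gives $u\ge mx\Im k$.

Hence $\h$ exists, $u\ge mx\h$, and $e^{ix\Theta}$ is inner. By \eqref{T}, $e^{ix\Theta}T^{-1}\in\cN$. So $e^{ix\Theta}V^{-1}$ is inner too. Its determinant has modulus $e^{u-mx\h}\ge1$, so it is a unitary constant.
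\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
$(i)$ If $\cA(Q)=\rho$, then \eqref{aff} holds with $S>0$. By \eqref{as}, $S^{-2}=\lim_{\kappa\to\infty}2\kappa g^\rho(-\kappa^2)$, and $P$ is fixed by $M_++M_-\to0$. So $\rho$ determines $M_\pm$ and hence $Q$. The normalized frames of $VQV^*$ and $\ol Q$ are $VAV^*$ and $\ol{A(\bar\zeta)}$, which gives the two symmetries. The remaining claims follow from Lemma \ref{flow} and Theorem \ref{pairs}.

$(ii)$ Assume \eqref{G}. Apply Lemma \ref{GL} to $M_+$ and $-M_-$ from Lemma \ref{high}, and reflect the second potential. We obtain $Q\in L^2_{\rm loc}(\R)$, continuous in $\rho$, with Weyl--Titchmarsh matrices $M_\pm$. By Theorem \ref{pairs} and Lemma \ref{strong}, $Q\in\cR_m(\Sigma)$ and $\cA(Q)=\rho$. Since $U(m)^J$ is compact, $\cA$ is a homeomorphism.

Conversely, let $\cA$ be onto. We use the classical device of random signs. Let $O_n$ be the union of the gaps with $n^2\le a_j<(n+1)^2$. For signs $\epsilon=(\epsilon_n)$ put
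\[
g_\epsilon(z)=(-z)^{-1/2}\exp\Big(\frac12\sum_n\epsilon_n\int_{O_n}\Big(\frac1{\lambda-z}-\frac1{\lambda+1}\Big)d\lambda\Big).
\]
Then $M_\pm=\mp(2g_\epsilon)^{-1}I$ is a pair with scalar monodromy. The potential with this monodromy is scalar by $(i)$. By \eqref{aff} its Green's function $g$ is a constant multiple of $g_\epsilon$.

Put $\kappa=-ik$, $F=2\kappa g$, and $L=\log F$. By \eqref{as}, $F\to1$. For $\epsilon\equiv1$ this forces $\sum_n\int_{O_n}(1+\lambda)^{-1}d\lambda<\infty$. For general $\epsilon$ it then gives
\[
\frac{2L}\kappa=\int_0^\infty e^{-\kappa s}w_\epsilon(s)\,ds,\qquad w_\epsilon(s)=\sum_n\epsilon_n\int_{O_n}\frac{1-\cos(s\lambda^{1/2})}\lambda\,d\lambda .
\]

The $A$-amplitude representation for locally integrable potentials \cite{GS00}, applied on both half-lines, gives an $\alpha\in L^1(0,2)$ such that
\[
F^{-1}=1+\kappa^{-1}\int_0^2\alpha(s)e^{-\kappa s}ds+O(e^{-3\Re\kappa/2})
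\]
on the ray $\arg\kappa=-\pi/4$. Expand the logarithm in convolution powers, noting that the primitive of $\alpha$ is bounded. The result is $\kappa L=\int_0^1\beta(s)e^{-\kappa s}ds+O(e^{-\Re\kappa})$ with $\beta\in L^1(0,1)$. A function in $L^1(0,1)$ whose Laplace transform is $O(e^{-\Re\kappa})$ on this ray vanishes. Hence $w_\epsilon''=2\beta\in L^1(0,1)$ for every $\epsilon$.

The finite function $\epsilon\mapsto\|w_\epsilon''\|_{L^1(0,1)}$ is lower semicontinuous. By Baire's theorem it is bounded on a cylinder set. Put $f_n(s)=\int_{O_n}\cos(s\lambda^{1/2})\,d\lambda$. Taking differences, we see that all finite sums $\sum\pm f_n$ are uniformly bounded in $L^1(0,1)$. Khintchine's and Minkowski's inequalities give $\sum_n\|f_n\|_1^2<\infty$.

By positivity of the Fej\'er kernel, for every integer $l\ge0$,
\[
\|f_n\|_1\ge\int_0^1f_n(s)(1-s)\cos(ls)\,ds\ge c\,\big|O_n\cap[l^2,(l+1)^2]\big| .
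\]
Taking $l=n+1$ shows that $O_n\subset[n^2,(n+2)^2]$ for large $n$. Then $|O_n|\le C\|f_n\|_1$, and \eqref{G} follows.
\end{proof}

Let $q=(-2ik)^{1/2}$, an outer function on $\D$ with $q(0)>0$.

\begin{lemma}\label{inf}
Assume \eqref{G} and \eqref{F}. For the frames of potentials in $\cR_m(\Sigma)$, the function $a=qA$ tends to a unitary matrix $a_\infty$ as $k=i\kappa\to i\infty$. The convergence is uniform over all such frames.
\end{lemma}

\begin{proof}
We use $F$ and $L$ from \eqref{L}, where now $L_\infty=0$. Let $\kappa\ge1$ and put
\[
u(z)=\int_\Sigma\|L\|\,d\omega_z,\qquad W(\kappa)=\sum_j\max_{[a_j,b_j]}G(\cdot,-\kappa^2).
\]
We first show that
\begin{equation}\label{u}
u(-\kappa^2)\le C\big(W(\kappa)+\kappa^{-1/2}\big).
\end{equation}

Let $\tau=\tr(F+F^{-1})/(2m)$. On $\Sigma$ one has $\tau\ge1$ and $\|L\|\le\log(2m\tau)$. Both $g$ and $zg$ are Herglotz, so $(-z)^{-1/2}\tau=\tr(2g-(2zg)^{-1})/(2m)$ is a Herglotz function, meromorphic in $\Omega$. Since $g$ increases in each gap, this function has at most $m$ poles, and hence at most $m+1$ zeros, per gap. It has none on $(-\infty,0)$. By (W1),
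\[
\int\log\tau\,d\omega_{-\kappa^2}\le\log\tau(i\kappa)+(m+1)W(\kappa),\qquad \log\tau(i\kappa)\le\|L(i\kappa)\|\le\frac{|\cO|}{2\kappa}.
\]
Let $\omega^0$ be harmonic measure for $\C\setminus[0,\infty)$ at $-\kappa^2$. On $\Sigma$ the measure $\omega_{-\kappa^2}-\omega^0$ is positive, with mass at most $|\cO|/(\pi\kappa)$. Also $\int\|L\|\,d\omega^0\le C\kappa^{-1/2}$, because $L$ is bounded in $L^2(dt)$. Together these bounds give \eqref{u}.

On $\T$ we have $\|a\|^2=\|qD\|^2\le e^{\|L\|}$. Hence $\|a\|$ and $\|qD\|$ are at most $e^{u/2}$ in $\D$. Choose $\varphi$ holomorphic for $k\in\C_+$ with $|\varphi|=e^{u/2}$. By symmetry of $u$ we can take $\varphi>0$ on the imaginary axis. Then $s=a/\varphi$ is contractive, and $s^{-1}=\varphi\,qDF^{-1}$. So the singular values of $s(i\kappa)$ lie in $[e^{-\delta(\kappa)},1]$, where $\delta(\kappa)=u(-\kappa^2)+\|L(i\kappa)\|$. The matrix Schwarz--Pick inequality gives
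\[
2\kappa\|s'(i\kappa)\|\le\|I-s^*s\|^{1/2}\|I-ss^*\|^{1/2}\le2\delta(\kappa).
\]
By \eqref{Gh} and \eqref{F}, $W(\kappa)\to0$ and $\int_1^\infty W(\kappa)\,d\kappa/\kappa<\infty$. In view of \eqref{u}, $s(i\kappa)$ converges uniformly to a unitary matrix, and $\varphi(i\kappa)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}\,$(i)$]
For $m=1$ take $\cA_\infty=\cA$. Now assume \eqref{F}, which holds for homogeneous sets by Lemma \ref{pot}. Let $\cA_\infty(Q)$ be the monodromy of the frame with $a_\infty=I$. This condition fixes $S$ in \eqref{aff}, so $\cA_\infty$ is injective.

Given $\rho$, let $A$ be the normalized frame of $Q=\cA^{-1}(\rho)$. Its limit $a_\infty$ is continuous in $\rho$ by Lemma \ref{inf}. The potential $a_\infty^{-1}Qa_\infty$ has the frame $a_\infty^{-1}A$, so $\cA_\infty$ maps it to $\rho$. Thus $\cA_\infty$ is a homeomorphism.

Suppose $a_\infty=I$. By \eqref{as}, $qA_x$ at $k=i\kappa$ is a positive scalar times $I+o(1)$. Its limit is unitary, hence equal to $I$. So Lemma \ref{flow} gives the linear flow. Stepanov almost periodicity follows from the continuity of $\cA_\infty^{-1}$.

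Let the total gap length be finite. By \eqref{L}, $2zL$ converges as $z=iy\to i\infty$, uniformly on $\cR_m(\Sigma)$. The limit is therefore a continuous function $\mathcal E(Q)$. At Lebesgue points $x$ of $Q$ one has $-2ik\,g(z,x)=I+Q(x)/(2z)+o(1/z)$ \cite{CG01}. Hence $Q(x)=\mathcal E(Q_x)$ a.e., which is the trace formula of \cite{CGHL00}. The right side is Bohr almost periodic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{alg}]
By Theorem \ref{main}\,$(i)$, $VQV^*=Q$ if and only if $V\cA(Q)V^*=\cA(Q)$. A family of normal matrices is simultaneously diagonalizable exactly when it commutes with a maximal torus of $U(m)$. For the last claim, let one $U_j$ be diagonal with distinct entries and another a cyclic permutation.
\end{proof}

This contains Theorem \ref{old}. For $J=\emptyset$ the set $U(m)^J$ is a point. With one gap, $Q$ is diagonalizable and has period $\pi/\eta_1$, so \cite{Ho65} identifies the entries.

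\begin{proof}[Proof of Corollary \ref{per}]
By \cite{CGHL00}, $Q$ is reflectionless. We show that $\Sigma$ is homogeneous and satisfies \eqref{G}.

Consider the eigenvalues $\tau$ of $T=T(z,p)$. By the multiplicity assumption, all are unimodular on $\Sigma$. For $z\in\Omega$ exactly $m$ lie in $\D$. Let $u(z)$ be the logarithm of the ratio of the largest to the smallest modulus among these $m$, and put $u=0$ on $\Sigma$. Then $u\ge0$ is continuous and subharmonic on $\C$.

The Volterra expansion of $T^{\pm1}$ gives $(\tau+\tau^{-1})/2=\cos pk+O(e^{p\Im k}/|k|)$. Hence $u\to0$ at infinity, and $u\equiv0$. So the ratios of these $m$ eigenvalues are constant. As $z=iy\to i\infty$, they are the eigenvalues of
\[
\psi_+(z,p)=e^{ipk}\Big(I+\frac1{2ik}\int_0^pQ\,dx+o(1/k)\Big).
\]
Therefore they coincide, and $\int_0^pQ\,dx=pcI$ for some $c\in\R$. The other $m$ eigenvalues coincide in the same way. By $\det T=1$ and the asymptotics they equal $1/\tau$.

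Thus $\Sigma=d^{-1}([-1,1])$ for $d=\tr T/(2m)$. By Rouch\'e's theorem, apart from finitely many gaps there is at most one gap near each $(\pi n/p)^2$, and there are no others. Its endpoints are periodic or antiperiodic eigenvalues. Since the mean of $Q$ is $cI$, the standard asymptotics (cf.\ \cite{CK06}) place them at $(\pi n/p)^2+c$ with square summable errors. So $\Sigma$ is homogeneous and \eqref{G} holds.

Theorem \ref{dyn}\,$(i)$ and $Q_p=Q$ give $e^{2i\eta_jp}=1$ for all $j$. Hence all elements of $\cR_1(\Sigma)$ and $\cR_m(\Sigma)$ are $p$-periodic. Theorem \ref{main} and \cite{CGHL00} complete the proof.
\end{proof}

\section{Potentials That Are Not Almost Periodic}\label{s5}

The potential constructed below is modeled on the square of a scalar Dirac operator with spectrum $\wt\Sigma$. We show that its phase is unbounded but has no linear drift.

\begin{proof}[Proof of Theorem \ref{dyn}\,$(ii)$]
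By taking direct sums we may assume $m=2$. Index the gaps of $\wt\Sigma$ by $\wt J\supset J$, with $J$ labelling the positive ones. Let $t_j$ be the point of the $j$th gap at which $\h$ takes its maximum $h_j$. By \eqref{Gh}, the Widom condition, and the failure of \eqref{F},
\begin{equation}\label{sums}
\sum_{j\in\wt J}\frac{h_j}{1+t_j^2}<\infty,\qquad\sum_{j\in J}\frac{t_jh_j}{1+t_j^2}=\infty .
\end{equation}
The function $k$ is a covering map $\D\to\wt\Omega$. Each $\gamma_j$ acts as $k\mapsto-k$, and $\zeta\mapsto\bar\zeta$ acts as $k\mapsto-\bar k$. On $\T$, the side of $\wt\Sigma$ is $\wt\vs=\vs\sgn k=i\vs q/\bar q$. For $\mu\in\cO$ let $\Phi_\mu$ be the Blaschke product with $|\Phi_\mu|=e^{-\wt G(k,\mu)}$ and $\Phi_\mu(0)>0$. At gap edges put $\Phi_\mu=1$.

\smallskip
\emph{Step 1: Off-diagonal monodromy.}
Let $\mathcal D$ be the compact set of $Q\in\cR_2(\Sigma)$ for which all matrices in $\cA(Q)$ have zero diagonal. Let $\sigma_1,\sigma_3$ be the Pauli matrices. Such $U_j$ satisfy $\sigma_1U_j^t\sigma_1=U_j$. By Theorem \ref{main}\,$(i)$, $Q=\sigma_1\ol Q\sigma_1$, so $Q$ is real symmetric in a suitable fixed orthonormal basis. The normalized frame satisfies
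\begin{equation}\label{real}
\sigma_1\ol{A(\bar\zeta)}\sigma_1=A(\zeta),
\end{equation}
and so does $A_x$. Thus $A_x=\big(\begin{smallmatrix}p&\bar r\\r&\bar p\end{smallmatrix}\big)$ at $k=i\kappa$, with $p=p(\kappa,x)$ and $r=r(\kappa,x)$. This matrix is always invertible, and it is positive for $(\kappa,x)=(1,0)$. Hence $|r|<|p|$.

Let $\vartheta(x)$ be the continuous argument of $p(1,x)$ with $\vartheta(0)=0$. The normalized frame of $Q_x$ is $A_x\diag(e^{-i\vartheta},e^{i\vartheta})$. So $Q_x\in\mathcal D$, and the upper right entry of the $j$th matrix in $\cA(Q_x)$ is a constant multiple of
\begin{equation}\label{entry}
e^{2i\eta_jx+2i\vartheta(x)} .
\end{equation}

\smallskip
\emph{Step 2: Divisors.}
Fix a nonzero row $v=(c,\bar c)$, and let $e_1=(1,0)^t$. For $Q\in\mathcal D$ with its normalized frame, put
\[
w=q\,vAe_1,\qquad w^\flat=q\,e_1^*Dv^*,\qquad R=iww^\flat=k\,vgv^*+\beta,
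\]
where $\beta=k\,vA\sigma_3Dv^*$ is single-valued on $\Omega$. On $\T$ we have $w^\flat=\wt\vs\bar w$ and $R=i\wt\vs|w|^2$. Apply DCT to $vgv^*$ and to $(\beta-\beta(-1))/(z+1)$. This gives
\[
R(k)=\text{const}+\frac1{2\pi}\int_{\partial\wt\Omega}|w|^2\Big(\frac1{t-k}-\frac t{1+t^2}\Big)|dt| .
\]
By \eqref{real} and the form of the monodromy, $w\not\equiv0$, and $|w|$ is a function of $k$ invariant under $k\mapsto\bar k$. So $R(k)$ and $\ol{R(\bar k)}$ have the same boundary values, and the constant is real. Thus $R$ is a Herglotz function, holomorphic in $\wt\Omega$.

Let $\mu_j$ be the point of the closed $j$th gap which separates $\{R<0\}$ from $\{R>0\}$. If it is interior, it is a simple zero of $R$. Put $\epsilon_j=1$ if $w$ vanishes there, and $\epsilon_j=-1$ if $w^\flat$ does. With the two signs identified at the edges, $(\mu_j,\epsilon_j)$ is a point of a circle. It depends continuously on $Q\in\mathcal D$, since the frame does. By (W1) for $\wt\Omega$, neither $w$ nor $w^\flat$ has a singular factor. Hence
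\begin{equation}\label{w}
w^2=\text{const}\cdot R\prod_{j\in\wt J}\Phi_{\mu_j}^{\epsilon_j}.
\end{equation}

\smallskip
\emph{Step 3: An extremal potential.}
We choose $Q$ and $v$ so that $(\mu_j,\epsilon_j)=(t_j,\sgn t_j)$ for all $j$. Let
\[
R_0(k)=i\exp\int_\cO\frac{\xi(s)}{s-k}\,ds,\qquad k\in\C_+,
\]
where $\xi(s)=\frac12\sgn(t_j-s)$ on the $j$th gap. This extends to a Herglotz function holomorphic in $\wt\Omega$. By (W1), $R_0=O^2\prod_{j\in\wt J}\Phi_{t_j}$ with $O$ outer. Put
\[
w=O\prod_{j\in J}\Phi_{t_j},\qquad y_1=w/q,\qquad y_2(\zeta)=\ol{y_1(\bar\zeta)} .
\]
Since $|w|$ is invariant under $k\mapsto\bar k$, each $\gamma_j$ interchanges $|y_1|$ and $|y_2|$. So $y=(y_1,y_2)$ has a monodromy $\rho$ with off-diagonal $U_j$.

As $R_0$ is Herglotz, $\int_{\wt\Sigma}|R_0|(1+t^2)^{-1}dt<\infty$, so $y\in\cH_1(\rho)$. Moreover $i\vs\bar y_1=-iR_0/(qw)\in\cN$, and by reflection $i\vs\bar y_2\in\cN$. Let $Q=\cA^{-1}(\rho)$. Lemma \ref{ker}\,$(ii)$ gives $y=vA$ for a constant row $v$, and \eqref{real} gives $v=(c,\bar c)$. This is the required choice.

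\smallskip
\emph{Step 4: A formula for the phase.}
Let $(\mu_j(x),\epsilon_j(x))$ be the divisor of $Q_x$. Put $w_x=q\,vA_xe_1$, which is the function $w$ of $Q_x$ up to a constant factor. For $\kappa\ge1$ let
\[
\phi_\kappa(s)=\frac s{s^2+1}-\frac s{s^2+\kappa^2},\qquad\text{so that}\qquad|\phi_\kappa(s)-\phi_\kappa(t)|\le\frac{C(1+(s-t)^2)}{1+t^2}.
\]
By \eqref{Po} and \eqref{mom}, for $\mu$ in the $j$th gap,
\[
\arg\Phi_\mu(i)-\arg\Phi_\mu(i\kappa)=\frac1\pi\int_\cO\wt G(\mu,s)\phi_\kappa(s)\,ds=\phi_\kappa(t_j)\h(\mu)+O\Big(\frac{h_j}{1+t_j^2}\Big).
\]
The argument of $R$ in $\C_+$ varies by at most $\pi$. Since $|r|<|p|$, the arguments of $w_x(i\kappa)$ and $cp(\kappa,x)$ differ by less than $\pi/2$. So \eqref{w} and \eqref{sums} give, uniformly in $x$ and $\kappa$,
\[
2\arg p(1,x)-2\arg p(\kappa,x)=\sum_{j\in\wt J}\phi_\kappa(t_j)\epsilon_j(x)\h(\mu_j(x))+O(1).
\]
Subtract the same identity for $x=0$. By \eqref{as}, $\arg p(\kappa,x)-\arg p(\kappa,0)\to0$ as $\kappa\to\infty$. By Step 3 all terms in the resulting sum have one sign. Monotone convergence yields $2\vartheta(x)=-S(x)+O(1)$, uniformly in $x\in\R$, where
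\begin{equation}\label{S}
S(x)=\sum_{j\in\wt J}\frac{|t_j|}{1+t_j^2}\Big(h_j-\epsilon_j(0)\epsilon_j(x)\h(\mu_j(x))\Big)\ge0 .
\end{equation}

\smallskip
\emph{Step 5: Conclusion.}
Suppose $Q$ is Stepanov almost periodic. Then every continuous function on $\mathcal D$ is Bohr almost periodic along the orbit of $Q$. By Bohr's theorem on mean motion, the argument of a unimodular almost periodic function is linear plus almost periodic. By \eqref{entry} this applies to $\vartheta$. Since $\vartheta$ is bounded above on all of $\R$, it has no linear part. Hence $S$ is bounded.

The theorem also applies to the angle $\theta_j(x)$ of $(\mu_j(x),\epsilon_j(x))$ on its circle, all circles being oriented alike. So $\theta_j=\nu_jx+p_j(x)$ with $p_j$ almost periodic. We compute the $\nu_j$ by the usual Abel map argument.

For $j,l\in J$ let $\omega_{jl}$ be the harmonic measure in $\wt\Omega$ of the part of $\wt\Sigma$ between these two gaps. Continue \eqref{w} around a loop enclosing that part. By Lemma \ref{flow},
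\[
\sum_{n\in\wt J}\epsilon_n(x)\,\omega_{jl}(\mu_n(x))\equiv\text{const}\pm\frac2\pi(\eta_l-\eta_j)x\pmod1 .
\]
For $n\ne j,l$, the function $\omega_{jl}$ has the same value, $0$ or $1$, at both edges of the $n$th gap. By the maximum principle it differs from this value by at most $C\wt G(\cdot,i)$ on the gap. Modulo integers, these terms therefore add up to a bounded continuous function of $x$. Across the gaps $j$ and $l$, the function $\omega_{jl}$ passes between $0$ and $1$ in opposite directions. So these two terms lift to $\pm(\theta_j-\theta_l)/\pi+O(1)$.

It follows that $\nu_j=\nu\pm2\eta_j$ for $j\in J$, with $\nu$ and the sign independent of $j$. Thus the rational relations among the $\nu_j$ form a space of dimension at most one. After omitting one index from $J$, the $\nu_j$ are independent.

For any $N$ of the remaining indices, say $1,\dots,N$, the curve $(\theta_1,\dots,\theta_N)$ is dense in the $N$-torus. To see this, approximate $(p_1,\dots,p_N)$ uniformly by a trigonometric polynomial $P(\nu_1x,\dots,\nu_Nx,\nu'x)$. Here $\nu'$ is a finite list of further frequencies, all frequencies are independent, and $P$ has a period in $2\pi\mathbb N$ in each variable. By Brouwer's theorem, $\theta\mapsto\theta+P(\theta,0)$ maps $\R^N$ onto itself. Kronecker's theorem then gives the density.

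In particular, for some $x$ the points $\mu_1(x),\dots,\mu_N(x)$ are so close to gap edges that $\h(\mu_j(x))\le h_j/2$. By \eqref{S} and \eqref{sums}, $S$ is unbounded. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}\,$(iii)$]
We use a comb map as in \cite{MO75}. For each $n\ge1$ choose $8^n$ points $\eta$ in $[2^n,2^n+4^{-n}]$, so that all the chosen points are rationally independent. Remove from $\C_+$ the vertical slits of height $4^{-n}$ based at the points $\pm\eta$. Let $\Theta(k)$ be the symmetric conformal map of $\C_+$ onto this domain, with $\Theta(0)=0$ and $\Theta(i\kappa)\sim i\kappa$. Put $\wt\Sigma=\Theta^{-1}(\R)$ and $\Sigma=\{t^2:t\in\wt\Sigma\}$.

Compare harmonic measures at $i\kappa$, $\kappa\to\infty$, with those of a half-plane from which a half-disk of radius $2\cdot4^{-n}$ is removed. This shows that the gaps of the $n$th group have total length $O(4^{-n})$ in the variable $k$. So $|\cO|<\infty$. The set $\Sigma$ is a union of nondegenerate intervals accumulating only at infinity, and $\Omega$ is regular.

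Since $\Im\Theta-\Im k$ is bounded, $\Im\Theta=\h$. Thus the $\eta_j$ are the chosen points, and the $h_j$ are the heights of the slits. The function $\Re\Theta(t)-t$ is the Hilbert transform of an $L^2$ function, and $\Re\Theta$ is nondecreasing on $\R$. Hence $\Re\Theta(t)-t$ is bounded, and $a_j\asymp4^n$ in the $n$th group. Consequently
\begin{gather*}
\sum_j(b_j-a_j)\le C\sum_n2^{-n},\qquad\sum_j\frac{h_j}{1+a_j}\le C\sum_n2^{-n},\\
\sum_j\frac{h_j}{(1+a_j)^{1/2}}\ge c\sum_n1=\infty .
\end{gather*}
So \eqref{G} holds, \eqref{F} fails, and $\Omega$ is a Widom domain by \eqref{Gh}.

Suppose DCT fails. For a Widom set made of intervals on a half-line which accumulate only at infinity, \cite[Lemma 7.1]{Yu11} then provides an entire function $f\not\equiv0$, of Smirnov class in $\Omega$, with $\int_\Sigma|f|(1+\lambda)^{-1}d\lambda<\infty$. The entire function $f(k^2)$ is of Smirnov class in both half-planes. By Krein's theorem it has exponential type zero.

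The integral bound gives real points $s_n$, $n\in\mathbb Z$, with $|s_n-n|\le1/4$ and $|f(s_n^2)|\le C(1+|n|)$. By the Duffin--Schaeffer theorem \cite{DS45}, a function of type zero which is bounded on such a sequence is constant. Dividing $f(k^2)$ by a linear factor if it has a zero, we see that $f$ is a polynomial. The integral bound then forces $f\equiv0$, a contradiction. Hence Hypothesis \ref{hyp} holds.
\end{proof}

\end{document}
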